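# Global regularity and transverse asymptotic stability of line solitary waves for the ionic Euler–Poisson system in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small line solitary waves of the two-dimensional Euler–Poisson system for ions are nonlinearly asymptotically stable under small localized irrotational perturbations. The solutions stay smooth for all time, the radiation scatters, and the crest keeps a phase shift, which we compute to leading order. The same holds for every wave of finite amplitude that is supersonic and linearly stable in an exponentially weighted space.

## 1. Introduction

Irrotational flows of ions, with electrons in Boltzmann equilibrium, are governed by
$$
\partial_tn+\operatorname{div}((1+n)\nabla\psi)=0,\qquad \partial_t\psi+\tfrac12|\nabla\psi|^2+h(1+n)+\phi=0,\qquad \Delta\phi=e^\phi-1-n.\tag{1.1}
$$
We take $(x,y)\in\mathbb R^2$. The density is $1+n$, the velocity is $\nabla\psi$, and $\phi$ is the electric potential. The pressure $P$ is smooth with $P'>0$, and $h(\rho)=\int_1^\rho P'(s)\,ds/s$. We put $K=P'(1)$ and $c_s=\sqrt{1+K}$.

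In three dimensions, global stability of the constant state was proved by Guo and Pausader [GP], and for cold ions in [EJW]. The planar results [IP, LW] concern the electron model, whose dispersion is of Klein–Gordon type. In one dimension, small solitary waves are linearly stable [HS, BK2, MYZ]. Singularities can form there [BCK], and the nonlinear result [BCM] assumes that the solution stays close to the wave for all time.

In the plane, the long-wave limit of (1.1) is the KP-II equation. Its line solitons are stable by work of Mizumachi [M1, M2], extended to the Benney–Luke equation in [MS]. These models are globally well posed at the level of their conservation laws, so the radiation behind the wave does not have to be followed. For a quasilinear system it does, since it might form a shock. Rousset and Sun [RS] state the expectation that a KP-II limit should imply transverse stability of small waves, and they prove this for (1.1) in $\mathbb R^3$.

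We treat the plane, which is the setting of the KP-II theory. The nonlinear argument of [RS] uses the decay of the phase shift and the time integrability of the Lipschitz norm of the perturbation. In the plane, both fail already for the linearized equations.

### 1.1. Existence of line solitary waves

A line solitary wave is a solution $Q_c(x-ct)$, where $Q_c=(n_c,\psi_c,\phi_c)$, $c>c_s$, $n_c$ is even, and $\psi_c(+\infty)=0$. A dot denotes $\partial_c$. Fix $a\in(0,1/8]$, and call a function *localized* if it is $O(e^{-4a|x|})$ together with all its derivatives. We use the following properties.

**(W)** We have $1+n_c>0$, $e^{\phi_c}\ge1/2$ and $c-\psi_c'>\sqrt{P'(1+n_c)}$. The functions $n_c,\psi_c',\phi_c,\dot n_c,\dot\psi_c',\dot\phi_c$ are localized.

If $2c_s^2+P''(1)\neq0$ and $c-c_s$ is small, there is a wave of amplitude $O(c-c_s)$; see [BK1] and [RS, Theorem 1.1]. We call these the *small waves*. Their profiles are homoclinic orbits, depending smoothly on $c$, of a saddle whose exponent is asymptotic to $\sqrt{2c_s(c-c_s)}$. Hence they satisfy (W) with $a=\frac14\sqrt{c-c_s}$.

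### 1.2. Main result

**Theorem 1.1.** *There is an absolute integer $M$ with the following property. Let $Q_c$ be a small wave or, more generally, a wave satisfying (W) and the linear stability condition (S) of §1.3. There are $\delta_0,C>0$ such that, if*
$$
(n,\psi)|_{t=0}=(n_c+n_0,\psi_c+\psi_0),\qquad \delta:=\|(1+x^2+y^2)(1+e^{ax})(n_0,\nabla\psi_0)\|_{H^M}\le\delta_0,
$$
*with $\psi_0\to0$ as $x\to+\infty$, then (1.1) has a unique global solution whose density and velocity differ from those of the wave by an element of $C([0,\infty);H^M)$. There are functions $\gamma(t,y)$ and $p(t,y)$ such that, with $z=x-ct-\gamma$,*
$$
n=n_c(z)+p\,\dot n_c(z)+\tilde n,\qquad \nabla\psi=\psi_c'(z)(1,-\gamma_y)+p\,\dot\psi_c'(z)(1,0)+\tilde v,\tag{1.2}
$$
*and the following hold.*

1. *The radiation $u=(\tilde n,\tilde v)$ satisfies $\|u\|_{L^2_tW^{1,\infty}}\le C\delta$ and*
$$\|u\|_{H^M}+(1+t)^{5/12}\|u\|_{W^{2,4}}+(1+t)^{3/4}\|e^{az}u\|_{H^M}\le C\delta.$$
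2. *We have $\|\gamma\|_{L^\infty}\le C\delta$, and $\|\partial_y^j(\gamma_y,p)\|_{L^r}\le C\delta(1+t)^{-(j+1-1/r)/2}$ for $j=0,1$ and $r=1,2$.*
3. *In $H^{M-1}$, $u$ is asymptotic to a solution of the system linearized at the constant state.*
4. *With $\lambda_1$ as in (S), for every $0<\lambda<\lambda_1$,*
$$\limsup_{t\to\infty}\sup_{|y|\le\lambda t}\Big|\gamma(t,y)-\frac{m_0}{2\lambda_1}\Big|\le C\delta^2,\qquad m_0=\frac{\iint(n_0\psi_c'+n_c\partial_x\psi_0)\,dx\,dy}{\partial_c\int n_c\psi_c'\,dx}.$$

In particular, the density and velocity converge to those of the shifted wave uniformly on the whole plane. No neutrality condition is imposed on the data. For waves that are not small, (S) is a hypothesis.

### 1.3. Transverse linear asymptotic stability

Put $\rho_c=1+n_c$ and $I_c(\eta)=(e^{\phi_c}+\eta^2-\partial_z^2)^{-1}$. The linearized operator is $L=L(D_y)$, where
$$
L(\eta)=\begin{pmatrix}\partial_z((c-\psi_c')\,\cdot\,)&-\partial_z\rho_c\partial_z+\eta^2\rho_c\\-h'(\rho_c)-I_c(\eta)&(c-\psi_c')\partial_z\end{pmatrix}.
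$$
Let $Y_\eta$ be the space with norm $\|e^{az}(f_1,f_2',\langle\eta\rangle f_2)\|_{L^2(\mathbb R)}$, and let $Y=Y_0$.

**(S)** Zero is an isolated eigenvalue of $L(0)$ of algebraic multiplicity two. For small $\eta$ it splits into
$$\lambda_\pm(\eta)=\pm i\lambda_1\eta-\lambda_2\eta^2+O(\eta^3),\qquad \lambda_1,\lambda_2>0,$$
with total Riesz projection $\mathbb P(\eta)$. For each small $\eta_0>0$ there is $\kappa>0$ such that
$$\sup_\eta\big\|e^{tL(\eta)}\big(1-\mathbf 1_{|\eta|\le\eta_0}\mathbb P(\eta)\big)\big\|_{Y_\eta\to Y_\eta}\lesssim e^{-\kappa t}.$$

**Theorem 1.2** (Rousset–Sun [RS, Theorems 1.3 and 2.1, Lemma A.1]). *Small waves satisfy (S) with $a=\frac14\sqrt{c-c_s}$.*

Their estimate is stated in $\mathbb R^3$, for the direct integral of the operators $L(|\zeta|)$, $\zeta\in\mathbb R^2$. By Plancherel's theorem and continuity in $\eta$, it is equivalent to the estimate above. Their small $\eta_0$ can be decreased, because $\operatorname{Re}\lambda_\pm<0$ for $\eta\ne0$. We use none of their nonlinear estimates.

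### 1.4. Main difficulties and outline of the proof

* **Critical modulation equations.** The pair $(\gamma_y,p)$ obeys a system of Burgers type, as in [M1, MS]. We need its exact decay rate. We modulate the phase in the manner of [JNRZ], and derive the divergence form of the nonlinearity from conservation of momentum. Near the wave we combine the weighted method of [PW] with high-frequency damping, as in [RS]. A weight of Goodman's type [Go] removes the need for small amplitude.

* **A wake at the KP-II scale.** The modulated crest emits waves whose part of frequency $N$ is only known to be $O(N^{1/2})$ in $L^2$. This is the critical scale of KP-II [HHK], without square summability. We use Strauss's $L^{4/3}$–$L^4$ scheme [St] with scale-invariant time weights, as in [CW]. This requires estimates without any loss for the normal form [Sh, GP].

* **A normal form with a slowly decaying source.** The source is too large to be divided by the resonance function $\Omega$. In each dyadic interaction, we first remove the waves emitted during the last $1/\Omega$ units of time. This plays the role of the modulation decomposition of [Bo].

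* **Degenerate dispersion.** On one circle of frequencies, linear waves decay only like $t^{-5/6}$. There we remove the action of the long waves by a truncated gauge transformation, in the spirit of [T].

* **Energy estimates.** A cubic correction, as in [HITW], reduces the energy estimate to an $L^2_tL^\infty$ bound. The source then produces a term that is not integrable in time. A second correction removes it, because the wave is supersonic.

**Organization.** Section 2 collects consequences of (S). Sections 3 and 4 treat the modulation and the weighted norms. Sections 5 and 6 contain the energy and decay estimates, and Section 7 concludes. The appendix proves the dispersive and multiplier estimates.

**Notations.** From now on, after a translation, the initial time is $t=1$. We put $z_0=x-ct$, $\|f\|_{H^j_a}=\|e^{az_0}f\|_{H^j}$ and $\|\cdot\|_r=\|\cdot\|_{L^r}$. The multiplier $P_{\le\lambda}$ has a smooth symbol equal to $1$ for $|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. For dyadic $N$, $f_N=P_Nf=(P_{\le N}-P_{\le N/2})f$. A multiplier has *order zero* if $|\nabla^jm|\lesssim|\xi|^{-j}$. We write $f^+=f$, $f^-=\bar f$, and
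$$I=(1-\Delta)^{-1},\qquad\sigma=\sqrt{K+I},\qquad\Lambda=|D|\sigma,\qquad\mathcal D=\partial_t-i\Lambda.$$
Implicit constants may depend on the wave, and $\kappa$ denotes small positive constants. Exponents written $C$ are absolute. We fix $k$ much larger than these exponents, and then $M$ much larger than $k$.

## 2. Spectral preliminaries

Let $q_1=(n_c',\psi_c')$ and $q_2=(\dot n_c,\dot\psi_c)$. The profile equations give $L(0)q_1=0$ and $L(0)q_2=-q_1$. Since $L(\eta)-L(0)$ is bounded and analytic in $\eta^2$, $\mathbb P$ is analytic in $\eta^2$. We write
$$\mathbb P(\eta)f=\sum_{j=1}^2(\ell_j(\eta)f)\,\mathbb P(\eta)q_j,\qquad \ell_i(\eta)q_j=\delta_{ij}.$$
The range of $L(0)$ is $\ker\ell_2(0)$. Integration by parts shows that the nonzero functional $f\mapsto\int(f_1\psi_c'-f_2n_c')$ vanishes on this range. Hence $\partial_c\int n_c\psi_c'\ne0$ and
$$\ell_2(0)f=\Big(\partial_c\!\int n_c\psi_c'\Big)^{-1}\int(f_1\psi_c'-f_2n_c')\,dz.\tag{2.1}$$
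Fix an even cutoff $\chi(\eta)$ with small support, equal to one near $0$, and put $\Pi=(\chi\mathbb P)(D_y)$.

**Lemma 2.1.** *For $r=1,2$, $\ \|e^{tL}(1-\Pi)f\|_{L^r_yY}\lesssim e^{-\kappa t}\|(1-\partial_y^2)^2f\|_{L^r_yY}$.*

*Proof.* By (S), the symbol $e^{tL(\eta)}(1-\chi\mathbb P)$ is $O(e^{-\kappa t})$ on $Y_\eta$, and $e^{tL(\eta)}$ is $O(1+t)$. The derivatives $\partial_\eta^jL$, $j\ge1$, are uniformly bounded on $Y_\eta$. By Duhamel's formula, each $\eta$-derivative of the symbol grows at most polynomially in $t$.

Interpolation on unit intervals in $\eta$ then shows that the first two derivatives decay exponentially. Passing from $Y_\eta$ to $Y$ costs $\langle\eta\rangle$. After division by $\langle\eta\rangle^4$, the kernel is therefore $O(e^{-\kappa t}\langle y\rangle^{-2})$ on $Y$. ∎

Similarly, $I_c(D_y)$ has an integrable kernel on the weighted spaces $L^2$ and $H^1$ in $z$, since $\partial_\eta^jI_c=O(\langle\eta\rangle^{-2})$ there.

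If $-\gamma\mathbb Pq_1+p\mathbb Pq_2$ evolves under $L(\eta)$, then $\gamma_t-p$ and $p_t$ are $O(\eta^2)(\gamma,p)$. Thus $b=(i\eta\gamma,p)$ solves $b_t=i\eta\mathsf A(\eta)b$, where $\mathsf A$ is smooth and
$$\mathsf A(0)=\begin{pmatrix}0&1\\\lambda_1^2&0\end{pmatrix}.$$
On $\operatorname{supp}\chi$, the matrix $\mathsf A$ is smoothly diagonalizable and $\operatorname{Re}\lambda_\pm\le-\kappa\eta^2$. Remove the translations $e^{\pm i\lambda_1\eta t}$ and apply $\|g\|_1^2\lesssim\|\hat g\|_2\|\hat g'\|_2$ to the kernel. For $f$ with spectrum in $\operatorname{supp}\chi$ and $r_0\le r$, this gives
$$\|\partial_y^je^{t\partial_y\mathsf A}f\|_r\lesssim\langle t\rangle^{-(j+1/r_0-1/r)/2}\|f\|_{r_0}.\tag{2.2}$$

## 3. Decomposition of the solution and modulation equations

### 3.1. The decomposition

In the density and velocity, (1.1) is a symmetrizable hyperbolic system with a smoothing nonlocal term. Local existence and uniqueness of perturbations in $H^M$, and propagation of $H^M_a$, are standard (compare [RS, Theorem 3.1]).

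Given $\gamma$, put $z=z_0-\gamma$ and write $(n,\psi,\phi)=Q_c(z)+W(t,z,y)$. Let $X$ consist of the first two components of $W-\gamma Q_c'$. We require
$$\gamma=-(\chi\ell_1)(D_y)X,\qquad p=(\chi\ell_2)(D_y)X.\tag{3.1}$$
The derivative of $X$ with respect to $\gamma$ is multiplication by $\partial_z(W_n,W_\psi)$. The implicit function theorem therefore gives $\gamma(1)$ and $p(1)$ of size $O(\delta)$ in $L^1\cap L^2$. It continues them in $L^2$ as long as this multiplier is small in $L^\infty_yY$. Both functions have compact spectrum, so additional $y$-derivatives cost nothing.

Write (1.2) as $n=\bar n+\tilde n$ and $\nabla\psi=\bar v+\tilde v$. Put $\bar\phi=\phi_c+p\dot\phi_c$, $\tilde\phi=\phi-\bar\phi$, and
$$\mathbf u=(u,\tilde\phi),\qquad b=(\gamma_y,p),\qquad\mathbf b=(b,\gamma_t),\qquad V=W-p\dot Q_c.$$
In the variables $(z,y)$,
$$V=\Big(\tilde n,-\int_z^\infty\tilde v_1,\tilde\phi\Big),\qquad\partial_zW_\psi=p\dot\psi_c'+\tilde v_1,\qquad\partial_yW_\psi=\tilde v_2+\gamma_y\partial_zW_\psi.\tag{3.2}$$
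In the variables $(x,y)$,
$$\begin{gathered}\partial_t\tilde n+\operatorname{div}((1+\tilde n)\tilde v)=F_n,\qquad\partial_t\tilde v+\nabla\big(\tfrac12|\tilde v|^2+h(1+\tilde n)+\tilde\phi\big)=F_v,\\(1-\Delta)\tilde\phi=\tilde n-(e^{\tilde\phi}-1-\tilde\phi)+F_\phi,\qquad\operatorname{curl}\tilde v=\partial_y(p\dot\psi_c'),\end{gathered}\tag{3.3}$$
where
$$\begin{aligned}F_n&=-p_t\dot n_c+\operatorname{div}\big[(c+\gamma_t)\bar ne_1-(1+\bar n)\bar v-\bar n\tilde v-\tilde n\bar v\big],\\F_v&=-p_t\dot\psi_c'e_1-\partial_y[(c+\gamma_t)p\dot\psi_c']e_2\\&\quad+\nabla\big[(c+\gamma_t)\bar v_1-\tfrac12|\bar v|^2-\bar v\cdot\tilde v-h(1+n)+h(1+\tilde n)-\bar\phi\big],\\F_\phi&=\bar n+\Delta\bar\phi-(e^{\bar\phi}-1)e^{\tilde\phi}.\end{aligned}$$

By a *remainder* we mean a combination of $\gamma_t-p$, $\partial_yb$, $\partial_y^2b$, $\mathbf b\otimes\mathbf b$ and $\mathbf u$, whose coefficients are localized in $z$ and depend smoothly on $\gamma$, $\mathbf b$ and these quantities. The profile equations and their $c$-derivatives show that $F_\phi$ is a remainder. They also show that $F_n$, $F_v$ and $\operatorname{curl}\tilde v$ have the form
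$$\varphi_0(z)p_t+\partial_y\big(\varphi_1(z)b_1+\varphi_2(z)b_2\big)+\operatorname{div}(\text{remainder}),\tag{3.4}$$
with $\varphi_j$ localized. For example, the linear part of $(c+\gamma_t)\bar n-(1+\bar n)\bar v_1$ is $(\gamma_t-p)n_c$.

### 3.2. The bootstrap norm

Let $Z$ denote $\partial_t$ or $\partial_y$ at fixed $z$, and put $[u]=\sum_N\langle N\rangle^k\|u_N\|_\infty$. Let $\mathcal M(T)$ be the least $\varepsilon$ such that, on $[1,T]$,
$$\|\gamma\|_\infty+t^{1/4}\|\mathbf b\|_2+t^{3/4}\|(Z\mathbf b,\gamma_t-p)\|_2\le\varepsilon,\tag{B1}$$
$$t^{3/4}\|\mathbf u\|_{H^M_a}+t\|Z\mathbf u\|_{H^8_a}\le\varepsilon,\tag{B2}$$
$$\|\mathbf u\|_{H^M}+\sup_NN^{-1/2}\|u_N\|_2\le\varepsilon,\tag{B3}$$
$$t^{5/12}\Big(\sum_N\langle N\rangle^{2k}\|u_N\|_4^2\Big)^{1/2}+t^{1/12}\sum_NN^{-1}\|u_N\|_4\le\varepsilon,\tag{B4}$$
$$\|[u]\|_{L^2(1,T)}\le\varepsilon.\tag{B5}$$
Until Section 7 we assume these bounds with $\delta\le\varepsilon\ll1$, and we put $\varepsilon_1=\delta+\varepsilon^2$. By Sobolev embedding and the elliptic equation in (3.3),
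$$\|\mathbf b\|_\infty\lesssim\varepsilon t^{-1/2},\qquad\|\mathbf u\|_{W^{9,4}}+\|\mathbf u\|_{W^{8,\infty}}\lesssim\varepsilon t^{-5/12}.\tag{3.5}$$
The coordinates $z$ and $z_0$ give equivalent Sobolev norms, with or without weights. For $r=1,2$ we write
$$|f|_r=\|e^{az}f\|_{L^r_yL^2_z},\qquad\vartheta_r=1-\tfrac1{2r}.$$

### 3.3. The modulation equations

For $\Psi=(n,\psi,\phi)$, system (1.1) is the Euler–Lagrange equation $E(\Psi)=0$ of
$$\mathcal L=n\psi_t+\tfrac12(1+n)|\nabla\psi|^2+\int_0^nh(1+s)\,ds+n\phi-\tfrac12|\nabla\phi|^2-(e^\phi-1-\phi).$$
In the variables $(t,z,y)$ it reads
$$E'(Q_c)(W-\gamma Q_c')+R=0,\tag{3.6}$$
where $R=(R_n,R_\psi,R_\phi)$ is at least quadratic in $W,\gamma_t,\gamma_y$ and their space derivatives. Eliminating the last component gives
$$\partial_tX-LX=\mathcal R:=(R_\psi,\,-R_n-I_cR_\phi).\tag{3.7}$$

**Lemma 3.1.** *For $j\le6$ and $r=1,2$, $\ |\nabla^jR|_r+t^{1/2}|\nabla^jZR|_r\lesssim\varepsilon^2t^{-\vartheta_r}$.*

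*Proof.* The function $W_\psi$ enters $R$ only through its gradient. By (3.2), $R$ is a sum of terms of the types $\varphi(z)\mathbf b\mathbf b$, $\mathbf b\mathbf u$ and $\mathbf u\mathbf u$. Here $\varphi$ is localized, the coefficients are smooth and bounded, and each factor carries at most two space derivatives. The first two types are bounded by (B1), (B2) and (3.5).

In the third type, put the weight on the factor that carries $Z$, if there is one. The weighted factor is $O(\varepsilon t^{-3/4})$ in $L^2$ without $Z$, and $O(\varepsilon t^{-1})$ with $Z$. For $r=2$, the other factor is $O(\varepsilon t^{-5/12})$ in $L^\infty$. For $r=1$, it is $O(\varepsilon)$ in $L^2_yL^\infty_z$. ∎

**Lemma 3.2.** *We have $\int R\cdot Q_c'\,dz=\partial_tG_0+\partial_yG_1+G_2$, where, for $r=1,2$,*
$$\|(G_0,G_1)\|_r+t^{1/2}\|Z(G_0,G_1)\|_r\lesssim\varepsilon^2t^{-\vartheta_r},\qquad\|G_2\|_r\lesssim\varepsilon^2t^{-3/2}.\tag{3.8}$$

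*Proof.* Let $\Psi_0=Q_c(z)+p\dot Q_c(z)$ and $f=\partial_x\Psi_0$, which is localized. For the moment let $\gamma,p,V$ be arbitrary. Expand
$$E(\Psi_0+V)=E(\Psi_0)+E'(\Psi_0)V+O(V^2),$$
multiply by $f$, and integrate in $x$.

For the first term, use the identity
$$E(\Psi)\cdot\Psi_x=\partial_x\big(\mathcal L-(1+n)\psi_x^2+\phi_x^2\big)-\partial_t(n\psi_x)-\partial_y\big((1+n)\psi_x\psi_y-\phi_x\phi_y\big)$$
at $\Psi_0$. The boundary term at $x=-\infty$ is a multiple of $p_y^2$.

For the second term, note that $E'(\Psi_0)$ is formally symmetric and that $E'(\Psi_0)f=\partial_xE(\Psi_0)$. Hence
$$\int E'(\Psi_0)V\cdot f=\int V\cdot\partial_xE(\Psi_0)+\partial_t\int(V_\psi f_n-V_nf_\psi)+\partial_y\int\mathcal K,$$
where $\mathcal K$ is bilinear in $(V,\partial_yV)$ and $(f,\partial_yf)$, with bounded coefficients. Altogether,
$$\int E(\Psi_0+V)\cdot f\,dx=\partial_tJ_0+\partial_yJ_1+G_2,\tag{3.9}$$
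$$G_2=\int V\cdot\partial_xE(\Psi_0)+\int O(V^2)\cdot f+O(p_y^2).$$
In the variable $z$, the $J_i$ are integrals of expressions with localized coefficients that are polynomial in $(b,p_y)$ and affine in $(V,\nabla V)$. Let $G_0$ and $G_1$ be their parts of degree at least two. They satisfy (3.8), by the proof of Lemma 3.1.

The function $\partial_xE(\Psi_0)$ is bounded by $e^{-4a|z|}(|\gamma_t-p|+|Z\mathbf b|+|p_{yy}|+|\mathbf b|^2)$. The term $O(V^2)$ has at most two derivatives. So (B1) and (B2) give the bound on $G_2$.

By (3.6), the linear part of (3.9) equals $-\int R\cdot Q_c'$ on a solution, while the full left side of (3.9) vanishes. Subtracting gives the identity. ∎

By (3.1) and (3.7), for some smooth symbol $m$,
$$b_t=\partial_y\mathsf Ab+\mathfrak r,\qquad\mathfrak r=(-\partial_y\chi\ell_1\mathcal R,\ \chi\ell_2\mathcal R),\qquad\gamma_t-p=m(D_y)\partial_yb-\chi\ell_1\mathcal R.\tag{3.10}$$
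We have $I_c(0)n_c'=\phi_c'$, and $\ell_2$ and $I_c$ are smooth in $\eta^2$. So (2.1) shows that $\ell_2\mathcal R$ is a multiple of $\int R\cdot Q_c'$, up to $\partial_y^2$ of a bounded functional of $R$. Therefore
$$\mathfrak r=\partial_t\mathsf G_0+\partial_y\mathsf G_1+\mathsf G_2,$$
where the $\mathsf G_i$ have spectrum in $\operatorname{supp}\chi$ and satisfy (3.8). Together with Lemma 3.1, this gives
$$\|(\mathfrak r,Z\mathfrak r)\|_r\lesssim\varepsilon^2t^{-1/2-\vartheta_r}.\tag{3.11}$$
The function $\tilde b=b-\mathsf G_0$ solves
$$\tilde b_t=\partial_y\mathsf A\tilde b+\partial_y\mathsf G+\mathsf G_2,\qquad\mathsf G=\mathsf G_1+\mathsf A\mathsf G_0.\tag{3.12}$$

### 3.4. A priori estimates for the modulation

**Proposition 3.3.** *For $r=1,2$,*
$$\|\gamma\|_\infty\lesssim\varepsilon_1,\qquad t^{-1/2}\|\mathbf b\|_r+\|(Z\mathbf b,\gamma_t-p)\|_r\lesssim\varepsilon_1t^{-\vartheta_r}.$$
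*The function $\mathfrak q=\|\partial_y^2b\|_2+\varepsilon_1t^{-5/4}$ satisfies*
$$\mathfrak q\lesssim\varepsilon_1t^{-6/5},\qquad\|\mathfrak q\|_{L^2(S,2S)}\lesssim\varepsilon_1S^{-3/4},\qquad\|Z(\partial_yb,\gamma_t-p)\|_2\lesssim\mathfrak q.$$

*Proof.* Apply Duhamel's formula and (2.2) to (3.12). On $[1,t/2]$, use the $L^1$ bounds (3.8) and let the derivative in $\partial_y\mathsf G$ fall on the kernel. Together with the data, this contributes $O(\varepsilon_1t^{(1-j)/2-\vartheta_r})$ to $\|\partial_y^j\tilde b\|_r$.

On $[t/2,t]$ the source is $O(\varepsilon^2t^{-1/2-\vartheta_r})$ in $L^r$. Integrating $\langle t-s\rangle^{-j/2}$ gives the same bound for $j=0,1$, and the same bound with a logarithm for $j=2$.

In $L^2(S,2S;L^2_y)$ there is no logarithm. To see this, split the integral at $S/2$ and use Plancherel's theorem, Young's inequality, and $\int_0^\infty\eta^2e^{-\kappa\eta^2\tau}d\tau\lesssim1$. The other bounds follow from (3.10), (3.11), Lemma 3.1 and $\|\gamma\|_\infty\le\|\gamma_y\|_1$. ∎

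## 4. Decay in the weighted space

### 4.1. Weighted estimates

**Proposition 4.1.** *We have $|\mathbf u|_r\lesssim\varepsilon_1t^{-\vartheta_r}$ for $r=1,2$, and $|Z\mathbf u|_2\lesssim\mathfrak q$. Moreover,*
$$\|\mathbf u\|_{H^M_a}+\|Z\mathbf u\|_{H^{M-1}_a}\lesssim\varepsilon_1t^{-3/4},\qquad\|Z\mathbf u\|_{H^8_a}\lesssim\varepsilon_1t^{-1}.$$

*Proof. Step 1: low regularity.* Apply Lemmas 2.1 and 3.1 to (3.7) and to its $Z$-derivative. We find that $(1-\Pi)X$ and its $y$-derivative are $O(\varepsilon_1t^{-\vartheta_r})$ in $L^r_yY$. Their $Z$-derivatives are $O(\varepsilon_1t^{-5/4})$ in $L^2_yY$. By (3.1) and (3.6),
$$(V_n,V_\psi)=(1-\Pi)X-(\mathbb P(D_y)-1)(\gamma q_1-pq_2),$$
$$V_\phi=I_c\big(V_n+R_\phi+p_{yy}\dot\phi_c-\gamma_{yy}\phi_c'\big).$$
Since $(\mathbb P(\eta)-1)q_j=O(\eta^2)$, the first two claims follow from Proposition 3.3 and (3.2).

*Step 2: high regularity.* Put
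$$D_t=\partial_t+\nabla\psi\cdot\nabla,\qquad\mathsf s=\sqrt{P'(1+n)},\qquad\varrho=\int_{\bar n}^n\frac{\sqrt{P'(1+s)}}{1+s}\,ds.$$
Then
$$D_t\varrho+\mathsf s\operatorname{div}\tilde v=f_1,\qquad D_t\tilde v+\mathsf s\nabla\varrho+\nabla\tilde\phi=f_2.\tag{4.1}$$
Each $f_i$ is the sum of a localized multiple of $u$, without derivatives, and a localized residual that depends only on the modulation. By (3.4), the residual is $O(\varepsilon_1t^{-3/4})$ in every $H^j_a$. The operator $e^{\phi_c}-\Delta$ is coercive in the weighted space, so
$$\|\tilde\phi\|_{H^{M+1}_a}\lesssim\|\tilde n\|_{H^{M-1}_a}+\varepsilon_1t^{-3/4}.\tag{4.2}$$

Let $\varpi(z_0)$ solve $\varpi'=(2a+C_*e^{-a|z_0|})\varpi$, so that $\varpi\sim e^{2az_0}$. Put
$$\mathcal E_a=\sum_{j\le M}\int\varpi|\nabla^j(\varrho,\tilde v)|^2.$$
By (W), $c-\partial_x\psi-\mathsf s\ge\kappa$. The flux terms in $\mathcal E_a'$ are therefore at most $-\kappa\sum_j\int\varpi'|\nabla^j(\varrho,\tilde v)|^2$.

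The terms quadratic in $u$ with a localized coefficient are bounded by $C_1\sum_j\int e^{-a|z_0|}\varpi|\nabla^j(\varrho,\tilde v)|^2$, with $C_1$ independent of $C_*$. We fix $C_*$ large enough to absorb them. The remaining commutators are $O(\varepsilon\mathcal E_a)$, by (B3). Using (4.2), and interpolating $H^{M-1}_a$ between $H^0_a$ and $H^M_a$, we obtain
$$\mathcal E_a'+\kappa\mathcal E_a\lesssim|u|_2^2+\varepsilon_1^2t^{-3/2}.$$
With Step 1, this gives the $H^M_a$ bound. The bound in $H^{M-1}_a$ follows from the equations. Interpolating it with $|Z\mathbf u|_2\lesssim\varepsilon_1t^{-6/5}$ gives the last claim. ∎

### 4.2. The equation of the radiation

Put
$$\alpha=\sigma\tilde n+i|D|^{-1}\operatorname{div}\tilde v,\qquad\omega=|D|^{-1}\operatorname{curl}\tilde v,\qquad U=(\alpha,\omega).$$
The unknowns $u$ and $U^\pm$ are related by multipliers of order zero. Since $\Lambda\omega=\sigma\operatorname{curl}\tilde v$, we may treat $\omega$ too as a forced wave. By (3.3),
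$$\mathcal DU=|D|\mathcal N+\mathcal F,\qquad\mathcal N=\mathcal N_2(U,U)+\mathcal N_3.\tag{4.3}$$
Here $\mathcal N_2$ is a finite sum of terms $m_0(m_1U^\pm\cdot m_2U^\pm)$, with multipliers $m_i$ of order zero. The term $\mathcal N_3$ collects the cubic terms and the products of $\mathbf u$ or $I\tilde n$ with $IF_\phi$. Thus
$$\|\mathcal N\|_2\lesssim\varepsilon^2t^{-5/6},\qquad\|\mathcal N_3\|_{4/3}\lesssim\varepsilon^2t^{-7/6}.\tag{4.4}$$
The source $\mathcal F$ is a sum of multipliers of order zero applied to the functions $F\in\{F_n,F_v,\nabla F_\phi,\operatorname{curl}\tilde v\}$. Let $Z_0\in\{\partial_t+c\partial_x,\partial_y\}$.

**Lemma 4.2.** *Each such $F$ can be written as*
$$F=\sum_{j=1}^2\varphi_j(z_0)\partial_y\tilde b_j+\varphi_0(z_0)\mathfrak r_2+\operatorname{div}G,\tag{4.5}$$
*with $\varphi_j$ localized, and*
$$\|e^{2a|z_0|}G\|_r\lesssim\varepsilon_1t^{-\vartheta_r},\qquad\|e^{2a|z_0|}Z_0G\|_2\lesssim\mathfrak q,$$
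$$\|e^{2a|z_0|}F\|_{H^{M-1}}+\|e^{2a|z_0|}Z_0F\|_{H^{M-2}}\lesssim\varepsilon_1t^{-3/4}.$$

*Proof.* Start from (3.4), and use
$$\partial_y(\varphi(z)b_j)=\varphi(z)\partial_yb_j-\partial_x(\varphi(z)\gamma_yb_j),\qquad\varphi(z)=\varphi(z_0)-\partial_x\int_0^\gamma\varphi(z_0-s)\,ds.$$
Then substitute $p_t=\lambda_1^2\partial_yb_1+\partial_y^2m(D_y)b+\mathfrak r_2$, with $m$ smooth, and $b=\tilde b+\mathsf G_0$. The bounds follow from (3.8), (3.11) and Propositions 3.3 and 4.1. Replacing $Z$ by $Z_0$, or differentiating a coefficient, produces a factor $O(\varepsilon t^{-1/2})$. ∎

Put $f_N=\min(t^{-3/4},Nt^{-1/4})$. For $t^{-1}\lesssim N\lesssim1$, we have
$$\|P_{\le2N}(D_y)\partial_y\tilde b\|_2+\|\mathfrak r\|_2+N\|e^{2a|z_0|}G\|_2\lesssim\varepsilon_1f_N.\tag{4.6}$$
Young's inequality now gives
$$\|\mathcal F_N\|_1\lesssim\varepsilon_1\langle N\rangle t^{-1/2}\quad(\text{all }N),\qquad\|\langle Nz_0\rangle\mathcal F_N\|_2\lesssim\varepsilon_1N^{1/2}f_N\quad(t^{-1}\lesssim N\lesssim1).\tag{4.7}$$

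## 5. Energy estimates in the usual Sobolev space

**Proposition 5.1.** *On $[1,T]$, $\ \|u\|_{\dot H^M}^2\lesssim\varepsilon_1^2+\varepsilon^3$.*

*Proof.* Put $\mathfrak e=[u]+\varepsilon t^{-11/20}$. By (B5), $\int\varepsilon\mathfrak e^2\,dt\lesssim\varepsilon^3$, so errors of size $\varepsilon\mathfrak e^2$ are acceptable. We use the forms $\mathcal T_m$ and the notion of size from the appendix.

*Step 1: the energy identity.* Let $\rho=1+n$, and let $(w_1,w_2,w_3)$ be a derivative of order $M$ of $(\tilde n,\tilde v,\tilde\phi)$. It solves
$$D_tw_1+\rho\operatorname{div}w_2=c_1,\qquad D_tw_2+h'(\rho)\nabla w_1+\nabla w_3=c_2,\qquad(e^\phi-\Delta)w_3=w_1+c_3.$$
The $c_i$ consist of localized terms and of commutators, whose quadratic parts have a derivative on each factor. Multiply the first equation by $h'(\rho)w_1+w_3$ and the second by $\rho w_2$. Use the third equation to rewrite $\int w_3D_tw_1$. This gives the derivative of
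$$\mathcal E=\frac12\sum\int h'(\rho)w_1^2+\rho|w_2|^2+|\nabla w_3|^2+e^\phi w_3^2.$$
Every term of $\mathcal E'$ contains a $c_i$ or a derivative of a coefficient.

We now use (3.3) to replace $\tilde\phi$ by $I\tilde n$, $\partial_t\tilde n$ by $-\operatorname{div}\tilde v$, and $\partial_t\tilde\phi$ by $-I\operatorname{div}\tilde v$. Terms with an exponentially localized factor are $O(\varepsilon_1^2t^{-3/2})$, by Proposition 4.1 and Lemma 4.2. Quartic terms are $O(\varepsilon^2\mathfrak e^2)$, by the Gagliardo–Nirenberg inequality. Thus
$$\mathcal E'=\mathcal T+O(\varepsilon_1^2t^{-3/2}+\varepsilon^2\mathfrak e^2),$$
where $\mathcal T$ is a finite sum of terms
$$\int\prod_{i=1}^3m_i(D)\nabla^{j_i}U^\pm,\qquad1\le j_i\le M,\qquad j_1+j_2+j_3=2M+1,$$
with $m_i$ of order zero. At frequencies $N_1\lesssim N_2\sim N_3$, the symbol $m$ has size $N_1N_2^{2M}$. With $\Phi=\sum_j\pm\Lambda(\xi^j)$, we have
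$$\mathcal T_m(g_1^\pm,g_2^\pm,g_3^\pm)=\frac d{dt}\mathcal T_{m/i\Phi}(g_1^\pm,g_2^\pm,g_3^\pm)-\sum_j\mathcal T_{m/i\Phi}(\dots,(\mathcal Dg_j)^\pm,\dots).\tag{5.1}$$
By Lemma A.2, the boundary terms produced by (5.1) below sum to $O(\varepsilon^3)$.

*Step 2: $N_2\lesssim\langle N_1\rangle$.* By (4.3) and Lemma 4.2,
$$\sum_N\langle N\rangle^{M-2}\|(\mathcal DU)_N\|_2\lesssim\mathfrak e.$$
In (5.1), put $\mathcal DU$ in $L^2$, one remaining factor in $H^M$, and the other in $[\,\cdot\,]$. The sum is $O(\varepsilon\mathfrak e^2)$. The factor $N_2^{2M}$ absorbs the singularity of $1/\Phi$ for small $N_2$.

*Step 3: a good unknown for $N_2\gg\langle N_1\rangle$.* Let $\chi_0$ be a smooth cutoff, at unit scale, to the region $z_0\le-(\log t)/(5a)$. Then $\|(1-\chi_0)\mathbf u\|_{H^M}\lesssim\varepsilon t^{-11/20}$. Near $\operatorname{supp}\chi_0$, the functions $\bar n,\bar v,\bar\phi$ are $O(t^{-4/5})$ with all their derivatives. Put
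$$\beta=K^{-1/2}\sigma(\chi_0\varrho)+i|D|^{-1}\operatorname{div}(\chi_0\tilde v),\qquad\text{so that}\qquad\|\beta-\alpha\|_{H^M}\lesssim\mathfrak e.$$
The high frequencies of $\omega$ are also $O(\mathfrak e)$ in $H^M$. At the cost of $O(\varepsilon\mathfrak e^2)$, we may therefore take both high factors of $\mathcal T$ to be $\beta^\pm$.

Let $\mathsf v$ and $\mathsf c$ be $\nabla\psi$ and $\mathsf s-\sqrt K$, multiplied by a slightly wider cutoff. Each is the sum of a smooth function of size $t^{-4/5}$ and a function that is $O(\varepsilon)$ in $H^M$ and $O([u])$ in $W^{1,\infty}$. By (4.1), up to errors $O(\mathfrak e)$ in $H^M$,
$$\begin{aligned}(\partial_t+\mathsf v\cdot\nabla)(\chi_0\varrho)+(\sqrt K+\mathsf c)\operatorname{div}(\chi_0\tilde v)&=0,\\(\partial_t+\mathsf v\cdot\nabla)(\chi_0\tilde v)+(\sqrt K+\mathsf c+K^{-1/2}I)\nabla(\chi_0\varrho)&=0.\end{aligned}$$
The multiplier $K^{-1/2}\sigma-1$ has order $-2$. The usual commutator estimates thus give, for $N\ge1$,
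$$\mathcal D\beta_N=\mathcal A\beta_N+r_N,\qquad\mathcal A=-\mathsf v\cdot\nabla+i\mathsf c|D|,\qquad\sum_NN^{2M}\|r_N\|_2^2\lesssim\mathfrak e^2.\tag{5.2}$$

*Step 4: no loss of derivatives.* Call $m'$ *admissible* if it has size $\langle N_1\rangle^CN_2^{2M}$ when the high factors have opposite signs, and size $\langle N_1\rangle^CN_2^{2M-1}$ when they have equal signs. By Lemma A.2, $m/i\Phi$ is admissible. For admissible $m'$ and $g$ of frequency $N_1$, we claim that
$$\sum_{N_2,N_3}\big|\mathcal T_{m'}(g,(\mathcal D\beta)^\pm,\beta^\pm)+\mathcal T_{m'}(g,\beta^\pm,(\mathcal D\beta)^\pm)\big|\lesssim\langle N_1\rangle^C\|g\|_\infty\,\varepsilon\mathfrak e.\tag{5.3}$$
For equal signs, and for the terms $r_N$, this is immediate from (5.2).

For opposite signs, the form is an average of expressions $\langle\mathcal S\beta_{N_2},\beta_{N_3}\rangle$, where $\mathcal S$ is a translation by $h_2/N_2$ followed by multiplication by a translate of $g$. We have
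$$\langle\mathcal S\mathcal Af,f'\rangle+\langle\mathcal Sf,\mathcal Af'\rangle=\langle[\mathcal S,\mathcal A]f,f'\rangle+\langle\mathcal Sf,(\mathcal A+\mathcal A^*)f'\rangle.$$
By Calderón's commutator estimate, $\mathcal A+\mathcal A^*$ and $[g,\mathcal A]$ are bounded on $L^2$ in terms of the Lipschitz norms of $\mathsf v,\mathsf c,g$. The translation changes the coefficients of $\mathcal A$ by $O(|h_2|N_2^{-1}\|\nabla(\mathsf v,\mathsf c)\|_\infty)$, which compensates for the derivative. This proves (5.3).

It remains to treat $\mathcal DU=|D|\mathcal N+\mathcal F$ in the low slot of (5.1). Since $\sum_N\langle N\rangle^CN\|\mathcal N_N\|_\infty\lesssim\mathfrak e^2$, only the terms $\mathcal T_{m'}(\mathcal F^\pm_{N_1},\beta^\pm,\beta^\pm)$ are left.

*Step 5: the source.* Use Bernstein's inequality from $L^1_xL^2_y$, which gains $N^{3/2}$, and interpolate the bounds of Lemma 4.2. This gives
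$$\sum_NN^{-1}\langle N\rangle^C\|\mathcal F_N\|_\infty\lesssim\varepsilon t^{-3/4},\qquad\sum_NN^{-1}\langle N\rangle^C\|Z_0\mathcal F_N\|_\infty\lesssim\varepsilon t^{-9/8}.\tag{5.4}$$
Split $\mathcal F_{N_1}$ smoothly according to the direction of its frequency $\xi^1$. Outside a narrow double cone around the $x$-axis, it is $N_1^{-1}$ times a multiplier of order zero applied to $\partial_y\mathcal F$. This part contributes $O(\varepsilon^3t^{-9/8})$.

Inside the cone, apply (5.1) again, with $\partial_t+c\partial_x$ in place of $\mathcal D$ in the low slot. The phase is
$$\Phi'=-c\xi^1_1\pm\Lambda(\xi^2)\pm\Lambda(\xi^3).$$
Since $|\nabla\Lambda|\le c_s<c$, we have $|\Phi'|\gtrsim N_1$, and $N_1m'/\Phi'$ is admissible. By (5.3) and (5.4), the resulting integrands are $O(\varepsilon\mathfrak e^2+\varepsilon^3t^{-9/8})$ and the boundary terms are $O(\varepsilon^3)$. Integration in time completes the proof. ∎

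## 6. Time decay estimates

**Proposition 6.1.** *The left sides of (B4) and (B5) are $O(\varepsilon_1)$. Moreover, $\|U_N\|_2\lesssim\varepsilon_1N^{1/2}$ for $N\le1/4$.*

The proof occupies this section.

### 6.1. The wave emitted by the crest

For an interval $J\subset[1,t]$, put
$$\mathcal U_J(t)=\int_Je^{i(t-s)\Lambda}\mathcal F(s)\,ds,\qquad U^{\rm lin}=e^{i(t-1)\Lambda}U(1)+\mathcal U_{[1,t]}.$$
Let $e_N=\min\big((N^3t)^{5/12},(N^3t)^{-1/20}\big)$ for $N\le1/4$, and $e_N=N^{-k-1}$ for $N>1/4$.

**Lemma 6.2.** *Uniformly in $J$,*
$$\|P_N\mathcal U_J\|_2\lesssim\varepsilon_1N^{1/2},\qquad\|P_N\mathcal U_J\|_4\lesssim\varepsilon_1t^{-5/12}e_N.$$
*The same bounds hold for $U^{\rm lin}$, and $\|[U^{\rm lin}]\|_{L^2_t}\lesssim\varepsilon_1$. If $\Omega t\ge2$, $Nt\gtrsim1$ and $J\subset[t-1/\Omega,t]$, then*
$$\|P_N\mathcal U_J\|_2\lesssim\varepsilon_1\Omega^{-1/2}f_N.\tag{6.1}$$

*Proof.* Write $\xi=(\xi_1,\eta)$ and $\tau=\Lambda(\xi)+c\xi_1$. For fixed $\eta$, the map $\xi_1\mapsto\tau$ is bi-Lipschitz, because $c>c_s$. Changing variables and using Plancherel's theorem gives the Kato smoothing estimate
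$$\Big\|\int_Je^{-is\Lambda}g(s)\,ds\Big\|_2\lesssim\|g\|_{L^1_{z_0}L^2_{s,y}}.\tag{6.2}$$
With (4.6), this proves (6.1).

*Low frequencies.* Let $N\le1/4$. We treat the three terms of (4.5) in turn.

By (6.2), $\operatorname{div}G$ contributes $O(\varepsilon_1N)$ in $L^2$. For $\mathfrak r$, use its $L^1$ bound for $s\le N^{-2}$ and (6.2) afterwards. It contributes $O(\varepsilon_1N|\log N|)$ in $L^2$. By Bernstein's inequality, both contributions are $O(\varepsilon_1N^{5/4})$ in $L^4$.

For the first term, insert Duhamel's formula for (3.12) and integrate the exponentials in $s$. The Fourier transform of its contribution is bounded by
$$\sum_\pm\frac{|\eta|\,\mathfrak m(\eta)}{|\lambda_\pm(\eta)-i\tau|},\qquad\mathfrak m(\eta)=|\widehat{\tilde b}(1,\eta)|+\int_1^T\big(|\eta\widehat{\mathsf G}|+|\widehat{\mathsf G}_2|\big)\,ds.$$
By (3.8),
$$\|\mathfrak m\|_{L^2(|\eta|\le2N)}\lesssim\varepsilon_1N^{1/2}+\varepsilon^2\int_1^\infty\min(Ns^{-3/4},s^{-5/4})\,ds\lesssim\varepsilon_1N^{1/2}.$$
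The function $\eta/(\lambda_\pm-i\tau)$ is $O(1)$ in $L^2_\tau$ and $O(|\eta|^{1/2})$ in $L^{4/3}_\tau$. The Plancherel, Hölder and Hausdorff–Young inequalities now give
$$\|P_N\mathcal U_J\|_2\lesssim\varepsilon_1N^{1/2},\qquad\|P_N\mathcal U_J\|_4\lesssim\varepsilon_1N^{5/4}.\tag{6.3}$$
This is the required bound when $N^3t\le1$.

*Decay.* Let $J\subset[S,2S]$. We can apply (6.2) directly. Since $|\tau|+|\eta|\gtrsim|\xi|$, we can also integrate by parts once in $s$ or $y$, and apply (6.2) to $Z_0F$. The boundary terms are $O(\varepsilon_1N^{-1}S^{-3/4})$. Hence
$$\|P_N\mathcal U_J\|_2\lesssim\varepsilon_1\min\big(\langle N\rangle^{1-M}S^{-1/4},\langle N\rangle N^{-1}S^{-3/4}\big)\lesssim\varepsilon_1N^{-3/4}\langle N\rangle^{-M/5}S^{-5/8}.\tag{6.4}$$
For $J\subset[1,2S]$, (4.7) and (A.1) give
$$\|P_N\mathcal U_J\|_\infty\lesssim\varepsilon_1S^{1/2}\begin{cases}t^{-1}\log(2+N^3t),&t^{-1/3}\le N\le1/4,\\N^{1/2}\langle N\rangle^Ct^{-5/6},&\text{all }N.\end{cases}\tag{6.5}$$
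We now use $\|g\|_4^2\le\|g\|_2\|g\|_\infty$. For $t^{-1/3}\le N\le1/4$, take (6.3) on $[1,N^{-2}]$ and (6.4) on the later dyadic intervals. The sum is
$$O\big(\varepsilon_1N^{-1/4}t^{-1/2}\log(2+N^3t)\big)=O(\varepsilon_1t^{-5/12}e_N).$$
For $N>1/4$, each dyadic interval contributes $\varepsilon_1N^{C-M/10}S^{-1/16}t^{-5/12}$, which is summable.

*The $L^2_tL^\infty$ bound.* By Bernstein's inequality, the frequencies $N\le t^{-1/4}$ contribute $O(\varepsilon_1t^{-13/24})$ to $[U^{\rm lin}]$. For the other frequencies, work on an interval $t\sim S'$.

If $S\ll S'$, one bound follows from (A.2) and (6.4), and another from (6.5). Their geometric mean is $\varepsilon_1\langle N\rangle^{C-M/10}S^{-1/16}S'^{-1/8}$. If $S\sim S'$, Bernstein's inequality and (6.4) give $\varepsilon_1N^{1/4}\langle N\rangle^{-M/5}S'^{-1/8}$. These bounds are summable over $S$, over $N\gtrsim S'^{-1/4}$, and over $S'$.

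Finally, $\|U_N(1)\|_1\lesssim\delta\langle N\rangle^{-M}$. So the free wave satisfies all these bounds, by Bernstein's inequality and (A.1). ∎

Put $\nu=t^{-1/3}$ and $d_N=\|U_N\|_4+\varepsilon t^{-5/12}e_N$. The sequence $d_N$ obeys (B4) up to a constant. Splitting the sum at $N=\nu$, we get
$$\sum_NN^{-\varsigma}d_N\lesssim\varepsilon t^{-5/12+\varsigma/3},\qquad0<\varsigma\le1.\tag{6.6}$$

### 6.2. Output frequencies $N\le1/4$

Consider one dyadic piece $\mathcal Q=P_N|D|\mathcal N_2(P_{N'}\,\cdot\,,P_{N''}\,\cdot\,)$ with fixed signs. Let $N_1$ and $N_2$ be the smallest and the largest of $N,N',N''$, and put
$$\Omega=N_1\min(1,N_2)^2.$$
Let $B$ be the bilinear operator obtained by dividing the symbol of $\mathcal Q$ by $i\Phi$. Then
$$\mathcal DB(f,g)=\mathcal Q(f,g)+B(\mathcal Df,g)+B(f,\mathcal Dg).$$
We remove the recently emitted waves by setting
$$\tilde U=U-\int_1^t\big(1-\Omega(t-s)\big)_+\,e^{i(t-s)\Lambda}\mathcal F(s)\,ds.$$
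This function solves
$$\mathcal D\tilde U=|D|\mathcal N+\Omega\,\mathcal U_{[t-1/\Omega,t]\cap[1,t]}.$$
The difference $U-\tilde U$ is an average of functions $\mathcal U_J$ with $J\subset[t-1/\Omega,t]$, so Lemma 6.2 applies to it.

Let $\theta=\theta_0(\Omega t)$, where $\theta_0$ is smooth, equals $0$ on $[0,2]$, and equals $1$ on $[4,\infty)$. Then
$$\begin{aligned}\mathcal Q(U,U)-\mathcal D\big(\theta B(\tilde U,\tilde U)\big)={}&(1-\theta)\mathcal Q(U,U)-\theta_tB(\tilde U,\tilde U)+\theta\big(\mathcal Q(U,U)-\mathcal Q(\tilde U,\tilde U)\big)\\&-\theta\big(B(\mathcal D\tilde U,\tilde U)+B(\tilde U,\mathcal D\tilde U)\big).\end{aligned}\tag{6.7}$$
Let $\mathcal B_N$ be the sum of the terms $\theta B(\tilde U,\tilde U)$ with output frequency $N$. Then $\mathcal B_N(1)=0$, and
$$\mathcal D(U_N-U^{\rm lin}_N-\mathcal B_N)=g_N,$$
where $g_N$ is the sum of $P_N|D|\mathcal N_3$ and the right sides of (6.7).

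**Lemma 6.3.** *We have*
$$\Big(\sum_{N\le1/4}\|g_N\|_{4/3}^2\Big)^{1/2}+t^{-1/12}\sum_{N\le1/4}N^{-1/4}\|g_N\|_{4/3}\lesssim\varepsilon^2t^{-11/12}.$$

*Proof.* The term $\mathcal N_3$ is covered by (4.4). By Lemma A.3, $\mathcal Q$ and $\Omega B$ map $L^2\times L^4$ and $L^4\times L^2$ to $L^{4/3}$ with norm $O(N)$. So the terms of (6.7) are bounded by
$$\text{(a) }\ \varepsilon NN'^{1/2}d_{N''},\qquad\text{(b) }\ N\Omega^{-1}N'\|\mathcal N_{N'}\|_2d_{N''},\qquad\text{(c) }\ \varepsilon N\Omega^{-1/2}f_{N'}d_{N''}.$$
Type (a) occurs only if $\Omega t\le4$, and there we may take $N'\le N''$. Types (b) and (c) occur only if $\Omega t\ge2$, with both orders of the inputs.

*Case $N\sim N_2$.* Here $\Omega\sim N_1N^2$. We sum over $N_1$, and ignore bounded shifts of the index $N$.

In (a), $N_1\lesssim(N^2t)^{-1}$, so the sum is $O(\varepsilon t^{-1/2}d_N)$.

In (b) and (c), $N\gtrsim\nu$, and $N_1$ takes $O(\log(2+N^3t))$ values. By (4.4) and (6.6), type (b) gives
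$$\sum_{N_1}\big(N^{-1}\|\mathcal N_{N_1}\|_2d_N+N_1^{-1}d_{N_1}\|\mathcal N_N\|_2\big)\lesssim\varepsilon t^{-1/2}d_N+\varepsilon t^{-1/12}\|\mathcal N_N\|_2.$$
Type (c) gives
$$\varepsilon\sum_{N_1}N_1^{-1/2}\big(f_{N_1}d_N+t^{-3/4}d_{N_1}\big)\lesssim\varepsilon t^{-1/2}d_N+\varepsilon^2t^{-1}.$$
The terms $t^{-1/2}d_N$ are summed by (B4) and (6.6). The others occur only for $N\gtrsim\nu$. They are summed by (4.4), orthogonality, and the Cauchy–Schwarz inequality.

*Case $N\ll N_2$.* Both inputs have frequency $\sim N_2$. The weight $\langle N_2\rangle^k$ in (B4) makes the sum over $N_2\ge1$ no worse than the term $N_2=1$. So we may take $\Omega=NN_2^2$.

In (a), $N\ll N_2\lesssim(Nt)^{-1/2}$, which forces $N\lesssim\nu$. The sum is
$$\lesssim\varepsilon^2N(Nt)^{-1/4}t^{-5/12}=\varepsilon^2t^{-11/12}(N/\nu)^{3/4}.$$
In (b) and (c), $N_2\gtrsim\max(N,(Nt)^{-1/2})$. The sum is
$$\lesssim\varepsilon^2\,\frac{t^{-5/4}+N^{1/2}t^{-7/6}}{\max(N,(Nt)^{-1/2})}\lesssim\varepsilon^2t^{-11/12}\min(N/\nu,\nu/N)^{1/2}.$$
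These bounds are summable in $N$, also after multiplication by $(N/\nu)^{-1/4}$. ∎

By (A.1), the Duhamel integrals $\mathcal G_N$ of $g_N$ satisfy
$$\Big(\sum_N\|\mathcal G_N\|_4^2\Big)^{1/2}\lesssim\varepsilon^2\int_1^t(t-s)^{-1/2}s^{-11/12}\,ds\lesssim\varepsilon^2t^{-5/12},$$
$$\sum_NN^{-1}\|\mathcal G_N\|_4\lesssim\varepsilon^2\int_1^t(t-s)^{-1/4}s^{-5/6}\,ds\lesssim\varepsilon^2t^{-1/12}.$$
By (A.3), $\sum_N\|\mathcal G_N\|_{L^2_tL^\infty}\lesssim\varepsilon^2$.

We turn to $\mathcal B_N$. Only interactions with $\Omega t\ge2$ occur in it, so $N_2\gtrsim\nu$. The second estimate of Lemma A.3 gives
$$\|\mathcal B_N\|_4\lesssim\varepsilon\sum_{N_1\lesssim N}(N_1/N)^{1/2}d_N+\varepsilon\sum_{N_2\gg N,\ \Omega t\ge2}\frac N{N_2}\langle N_2\rangle^2d_{N_2}.$$
By Schur's test, this is $O(\varepsilon^2t^{-5/12})$ in $\ell^2$. For each $N_2$, only $O(\log(2+N_2/\nu))$ values of $N$ occur. Hence also $\sum_NN^{-1}\|\mathcal B_N\|_4\lesssim\varepsilon^2t^{-1/12}$. This improves (B4) at the frequencies $N\le1/4$.

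The first and third estimates of Lemma A.3, with (6.6) and Bernstein's inequality, give
$$\|\mathcal B_N\|_2\lesssim\varepsilon^2t^{-1/6},\qquad\|\mathcal B_N\|_\infty\lesssim\varepsilon^2\big(N^{-1/2}t^{-2/3}+N^{-1}t^{-5/6}\big).\tag{6.8}$$
So $\sum_{N\ge t^{-1/4}}\|\mathcal B_N\|_\infty\lesssim\varepsilon^2t^{-13/24}$. The improved bound (B4) gives $\sum_{N\le t^{-1/4}}\|U_N\|_\infty\lesssim\varepsilon_1t^{-13/24}$. This improves (B5) at the same frequencies.

It remains to bound $U_N$ in $L^2$. For $t\le N^{-3}$, (4.3) and (4.4) give
$$\|U_N-U^{\rm lin}_N\|_2\lesssim\varepsilon^2Nt^{1/6}\le\varepsilon^2N^{1/2}.$$
For later times, use (6.8) and
$$\Big\|\int_S^te^{-is\Lambda}g_N\,ds\Big\|_2^2\lesssim\varepsilon^4\int_S^\infty\!\!\int_S^\infty|s-s'|^{-1/2}(ss')^{-11/12}\,ds\,ds'\lesssim\varepsilon^4S^{-1/3},\tag{6.9}$$
with $S=N^{-3}$.

### 6.3. Output frequencies $N>1/4$

At these frequencies, all the multipliers and dispersive estimates below lose at most $C$ derivatives. Interpolating (B4) with (B3), we can put $10k$ derivatives on each factor at the cost of a power of $t$ that tends to zero as $M\to\infty$. We therefore omit derivatives from the notation, and write $t^{\lambda+}$ for $t^{\lambda+1/100}$. This also absorbs logarithms. We call a term *good* if it is $O(\varepsilon^2t^{-25/24+})$ in $L^{4/3}$.

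*The regular interactions.* Put
$$P_*=1-P_{\le2^{-7}},\qquad\mu=2^{-12}t^{-1/8},\qquad U^{\rm lo}=(P_{\le\mu}-P_{\le2^{-12}/t})U.$$
We split $P_*|D|\mathcal N_2(U,U)$ into four parts.

* Interactions with an input of frequency $\lesssim1/t$ are good, because that input is $O(\varepsilon t^{-13/12})$ in $L^4$.
* Interactions of $U^{\rm lo}$ with $\omega$ are good, because the relevant frequencies of $\omega$ are $O(\varepsilon t^{-3/4})$ in $L^2$.
* Interactions of $U^{\rm lo}$ with $\alpha$ are written $A\alpha$. This defines a scalar, complex-linear operator $A$.
* The other interactions either pair $U^{\rm lo}$ with $\bar\alpha$, or have both input frequencies $\gtrsim\mu$. Let $\mathcal B$ be obtained from them by dividing the symbols by $i\Phi$.

By Lemma A.2, this division costs at most $\mu^{-1}$. Hence $\|\mathcal B\|_2\lesssim\varepsilon^2t^{-17/24+}$, and $A\mathcal B$ is good. Both $\mathcal DU$ and the terms in which $\partial_t$ falls on a cutoff are $O(\varepsilon t^{-3/4})$ in $L^2$. Since $\frac18-\frac34-\frac5{12}=-\frac{25}{24}$, the errors of this normal form are good.

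Thus $\alpha^\sharp=P_*\alpha-\mathcal B$ solves
$$\mathcal D\alpha^\sharp=A\alpha^\sharp+P_*\mathcal F_\alpha+\text{good terms},$$
up to the term $A(1-P_*)\alpha$. That term and its images below have frequencies less than $2^{-5}$, so we ignore it.

*The gauge transformation.* Let $\Theta$ be obtained from $A$ by dividing its symbol by $i\Phi$. Then $[\mathcal D,\Theta]=A+\Theta'$, where $\Theta'$ is $\Theta$ with $\mathcal DU^{\rm lo}$ in place of $U^{\rm lo}$. At low frequency $N_1$, the symbol of $\Theta$ has size $N_1^{-1}$. By (6.6) and Bernstein's inequality,
$$\sum_NN^{-1}\|U_N\|_{\mathcal X}\lesssim\varepsilon t^{-1/12},\quad\varepsilon t^{-1/6},\quad\varepsilon t^{-1/4}\tag{6.10}$$
for $\mathcal X=L^4$, $L^\infty_xL^4_y$ and $L^\infty$, respectively. By (A.4), $\Theta$ is therefore $O(\varepsilon t^{-1/4})$ on every $L^r$, also with the weight $\langle z_0\rangle^{3/10}$.

Put $\mathcal W=(1-\Theta+\frac12\Theta^2)\alpha^\sharp$. A direct computation gives
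$$\begin{aligned}\mathcal D\mathcal W={}&\tfrac12[A,\Theta]\alpha^\sharp+\tfrac12\Theta^2A\alpha^\sharp+(1-\Theta+\tfrac12\Theta^2)(P_*\mathcal F_\alpha+\text{good terms})\\&-\Theta'\alpha^\sharp+\tfrac12(\Theta'\Theta+\Theta\Theta')\alpha^\sharp.\end{aligned}$$
The symbols of $A$ and $\Theta$ are scalar and smooth in the high frequency. By the mean value theorem, their commutator gains a factor $\mu$. So the first term is $O(\varepsilon^3t^{-1/8-1/12-5/6+})$, which is good.

By (6.10), the second term is $O(\varepsilon^4t^{-1/4-1/12-5/6+})$. The parts of $\Theta'\alpha^\sharp$ coming from $|D|\mathcal N$ and from the cutoffs are $O(\varepsilon^2t^{-5/4+})$ and $O(\varepsilon^2t^{-13/12+})$. These are good, as are the corresponding terms with an extra factor $\Theta$.

We conclude that
$$\mathcal D\mathcal W=P_*\mathcal F_\alpha+g'+g'',$$
where $g'$ is good and $g''$ collects the remaining products containing $\mathcal F$. We claim that
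$$\|g''\|_{4/3}\lesssim\varepsilon^2t^{-11/12+},\qquad\|\langle z_0\rangle^{3/10}g''\|_{4/3}\lesssim\varepsilon^2t^{-23/30+}.\tag{6.11}$$
When $\mathcal F$ is the high factor, combine $\|\langle z_0\rangle P_*\mathcal F\|_2\lesssim\varepsilon t^{-3/4}$ with the $L^\infty_xL^4_y$ bound in (6.10). When $\mathcal F$ is the low factor, combine $\|\alpha^\sharp\|_4\lesssim\varepsilon t^{-5/12+}$ with (4.7) and
$$\sum_NN^{-1/2}f_N\lesssim t^{-1/2},\qquad\sum_NN^{-4/5}f_N\lesssim t^{-7/20}.$$
This proves (6.11).

*Duhamel's formula.* At these frequencies, the $L^{4/3}\to L^4$ decay is $|t-s|^{-5/12}$. Hence $g'$ contributes $O(\varepsilon^2t^{-5/12})$ in $L^4$.

For $g''$, let $J$ be an interval on which $t-s\ge\tau$. By (6.2), the Duhamel integral over $J$ is bounded in $L^2$ by $\|\langle z_0\rangle^{3/5}g''\|_{L^2(J\times\mathbb R^2)}$. By (A.1), it is bounded in $L^\infty$ by $\tau^{-5/6}\|g''\|_{L^1(J\times\mathbb R^2)}$. Complex interpolation gives
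$$\Big\|P_N\int_Je^{i(t-s)\Lambda}g''\,ds\Big\|_4\lesssim N^C\tau^{-5/12}\|\langle z_0\rangle^{3/10}g''\|_{L^{4/3}(J\times\mathbb R^2)}.$$
Decompose $[1,t/2]$ dyadically in $s$, and $[t/2,t]$ dyadically in $t-s$. Since $\frac{23}{30}-\frac1{100}>\frac34$, the sum is $O(\varepsilon^2t^{-5/12})$.

Since $\frac{11}{12}-\frac1{100}>\frac9{10}$, (A.3) bounds the Duhamel integral of $g'+g''$ by $O(\varepsilon^2)$ in $L^2_tL^\infty$.

Finally, $\mathcal W-P_*\alpha$ is $O(\varepsilon^2)$ in $L^{4/3}$ at $t=1$. At all times it is $O(\varepsilon^2t^{-2/3+})$ in $L^4\cap L^\infty$ and $O(\varepsilon^2t^{-1/4})$ in $L^2$. By (3.3) and Proposition 3.3, $P_*\omega$ is $O(\varepsilon_1t^{-3/4})$ in $H^M$. Together with Lemma 6.2, this completes the proof of Proposition 6.1. ∎

## 7. Proof of Theorem 1.1

We have $\mathcal M(1)\lesssim\delta$. The function $\mathcal M$ is continuous. For the low-frequency norms, this holds because $\|\partial_tu_N\|_2\lesssim N$ on bounded time intervals, by (3.3), (3.4) and $p_t\in L^1_y$.

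Propositions 3.3, 4.1, 5.1 and 6.1, together with the elliptic equation for $\tilde\phi$, show that
$$\mathcal M(T)\le\varepsilon\quad\Longrightarrow\quad\mathcal M(T)\le C_0(\delta+\varepsilon^{3/2}).$$
Take $\varepsilon=4C_0\delta$ with $\delta$ small. By continuity, $\mathcal M\le\varepsilon$ on the whole interval of existence. This bound keeps the density positive and $\partial_zW$ small. On bounded time intervals, it also bounds the $H^M$ distance to the unmodulated wave. So the solution and the decomposition are global, and assertions 1 and 2 hold.

We prove assertion 3. By (6.4), $e^{-it\Lambda}U_N^{\rm lin}$ converges in $L^2$ for each $N$. The nonlinear Duhamel integrals converge by (6.9), and by the same computation with the kernel $|s-s'|^{-5/12}$ when $N>1/4$. The normal form corrections tend to zero in $L^2$, and so does $\omega$. The uniform bound (B3) then gives convergence of $e^{-it\Lambda}\alpha$ in $H^{M-1}$.

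We prove assertion 4. By the proof of Proposition 3.3,
$$\|b-e^{(t-1)\partial_y\mathsf A}b(1)\|_1\lesssim\delta^2.$$
By (2.1) and (3.1), $\int b(1)\,dy=(0,m_0+O(\delta^2))$. Let $\Gamma_t$ be the heat kernel with diffusivity $\lambda_2$. Expand the symbol at $\eta=0$ and estimate the error as in the proof of (2.2). This gives
$$\gamma_y=\frac{m_0}{2\lambda_1}\big(\Gamma_t(y+\lambda_1t)-\Gamma_t(y-\lambda_1t)\big)+O(\delta^2)+o(1)\quad\text{in }L^1_y.$$
Integration from $y=-\infty$ completes the proof. ∎

## Appendix A. Dispersive and multiplier estimates

With $r=|\xi|$ and $s=1+r^2$,
$$\Lambda'=\frac{K+s^{-2}}\sigma,\qquad\Lambda''=\frac{r\,(Ks^2-4Ks-3)}{\sigma^3s^4}.$$
Thus $\kappa\le\Lambda'\le c_s$. On $(0,\infty)$, $\Lambda''$ has exactly one zero, which is simple and lies beyond $\sqrt3$.

**Lemma A.1.** *Let $\mathsf k_N(\tau)$ be the $L^1\to L^\infty$ norm of $e^{i\tau\Lambda}P_N$. Then*
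$$\mathsf k_N\lesssim\min\big(N^{3/2}|\tau|^{-1/2},|\tau|^{-1}\big)\quad(N\le1/2),\qquad\mathsf k_N\lesssim N^{1/2}\langle N\rangle^C|\tau|^{-5/6}\quad(\text{all }N).\tag{A.1}$$
*The $L^{4/3}\to L^4$ norm is $O(\mathsf k_N^{1/2})$. Moreover,*
$$\|e^{i\tau\Lambda}P_Nf\|_{L^2(|\tau|\le S;L^\infty)}\lesssim N^{1/4}\langle N\rangle^CS^{1/12}\|f\|_2,\tag{A.2}$$
$$\Big\|\int_1^te^{i(t-s)\Lambda}P_Ng\,ds\Big\|_{L^2_tL^\infty}\lesssim N^{3/8}\langle N\rangle^C\|s^{2/5}g\|_{L^2_sL^{4/3}}.\tag{A.3}$$

*Proof.* Write the kernel in polar coordinates. The phase is nonstationary unless the distance to the origin is comparable to $|\tau|$. In that region, the Bessel function contributes $\langle N\tau\rangle^{-1/2}$. Van der Corput's lemma in $r$ contributes $\langle N^3\tau\rangle^{-1/2}$ if $N\le1/2$, and $N^C|\tau|^{-1/3}$ otherwise. This proves (A.1). Estimate (A.2) follows from the $TT^*$ argument and Young's inequality.

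For data in $L^1$, (A.1) bounds the norm in $L^2(\tau\sim S;L^\infty)$ by $N^{1/2}\langle N\rangle^CS^{-1/3}$. Interpolating with (A.2) gives $N^{3/8}\langle N\rangle^CS^{-1/8}$ for data in $L^{4/3}$. Using Bernstein's inequality for $\tau\le1$, we obtain
$$\int_0^\infty\tau^{1/5}\|e^{i\tau\Lambda}P_Nf\|_\infty^2\,d\tau\lesssim N^{3/4}\langle N\rangle^C\|f\|_{4/3}^2.$$
Now (A.3) follows from the Cauchy–Schwarz inequality in $s$, since $\int_0^t(t-s)^{-1/5}s^{-4/5}\,ds$ is a constant. ∎

Let $\xi^1+\xi^2+\xi^3=0$, with $|\xi^j|\sim N_j$ and $N_1\lesssim N_2\sim N_3$. We write
$$\mathcal T_m(g_1,g_2,g_3)=\int m\prod_j\hat g_j(\xi^j)\,d\xi^1d\xi^2,$$
where $m$ includes smooth dyadic cutoffs. We say that $m$ has *size* $\mathsf B$ if its derivatives of order at most $10$ in $(\xi^1/N_1,\xi^2/N_2)$ are $O(\mathsf B)$. Fourier inversion then gives
$$\mathcal T_m=\int\mathcal K(h)\int g_1(\cdot-h_1/N_1)\,g_2(\cdot-h_2/N_2)\,g_3\;dh,\qquad\int\langle h\rangle|\mathcal K|\,dh\lesssim\mathsf B.\tag{A.4}$$
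So Hölder's inequality applies to $\mathcal T_m$.

Let $\Phi=\sum_j\pm\Lambda(\xi^j)$ and $\underline N=\min(1,N_2)$. Let $\angle$ be the angle between the lines spanned by $\xi^1$ and $\xi^2$.

**Lemma A.2.** *We have*
$$|\Phi|\gtrsim N_1\big(\underline N^2\langle N_1\rangle^{-2}+\angle^2\big),$$
*and $1/\Phi$ has size $N_1^{-1}(\langle N_1\rangle/\underline N)^C$. If $N_1\ll N_2$ and the last two signs agree, then $1/\Phi$ has size $N_2^{-1}$.*

*Proof.* Order the three lengths as $r_1\le r_2\le r_3$. Since $\Lambda$ increases and $\sigma$ decreases,
$$|\Phi|\ge\Lambda(r_1)+\Lambda(r_2)-\Lambda(r_3)\ge r_1\big(\sigma(r_1)-\sigma(r_1+r_2)\big)+\kappa(r_1+r_2-r_3).$$
The first term is $\gtrsim N_1\underline N^2\langle N_1\rangle^{-2}$. The second is $\gtrsim N_1\angle^2$, by Heron's formula.

In the last case of the statement, $|\Phi|\sim N_2$ and the rescaled derivatives of $\Phi$ are $O(N_2)$. In all other cases these derivatives are $O(N_1)$. When $N_1\ll N_2$, this follows from
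$$\Lambda(\xi^1+\xi^2)-\Lambda(\xi^2)=\int_0^1\xi^1\cdot\nabla\Lambda(\xi^2+s\xi^1)\,ds.\tag{A.5}$$
The size bounds follow. ∎

**Lemma A.3.** *Let $N_1\lesssim1$ and $\Omega=N_1\underline N^2$. Then*
$$|\mathcal T_{\Omega/\Phi}(g_1,g_2,g_3)|\lesssim\mathsf B\prod_j\|g_j\|_{p_j}$$
*in each of the following cases:*

1. *$(p_j)$ is a permutation of $(2,4,4)$, and $\mathsf B=1$;*
2. *$(p_j)$ is a permutation of $(2,4,4/3)$ with $p_1\ne4$, and $\mathsf B=N_1\underline N^{1/2}$;*
3. *$(p_j)$ is a permutation of $(4,4,4/3)$, and $\mathsf B=N_1^{1/2}$.*

*Proof.* Decompose smoothly into regions $\angle\sim\theta$, with $\underline N\le\theta\lesssim1$ dyadic. The first region is $\angle\lesssim\underline N$. Then decompose the direction of $\xi^2$ into double sectors $\Gamma$ of aperture $\theta$. On each piece, all three frequencies lie in a fixed enlargement of $\Gamma$.

Take the axis of $\Gamma$ as the first axis. Rescale the two components of $\xi^j$ by $N_j$ and $N_j\theta$, for $j=1,2$. We claim that all derivatives of $\Phi$ in these variables are $O(|\Phi|)$.

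For $\theta\sim1$, this follows from the proof of Lemma A.2. For small $\theta$, write $\Lambda=c_s|\xi_1|+\tilde\Lambda$. Since $N_j\lesssim\theta$, the function $\tilde\Lambda(\xi^j)$ is $N_j\theta^2$ times a smooth function of the rescaled variables. On each component of the piece, the linear part $c_s\sum_j\pm|\xi^j_1|$ either vanishes identically or equals $\pm2c_s|\xi^j_1|$ for some $j$.

If the linear part has size $N_2$, it dominates $\Phi$ and the claim follows. Otherwise, either $N_1\sim N_2$ or the last two signs are opposite. Then $\sum_j\pm\tilde\Lambda(\xi^j)$ is $N_1\theta^2$ times a smooth function, using (A.5) for $\tilde\Lambda$ in the second case. Since $|\Phi|\gtrsim N_1\theta^2$, and a nonzero linear part dominates, the claim follows again.

The piece of $\Omega/\Phi$ therefore has a kernel of $L^1$ norm $O(\underline N^2\theta^{-2})$. Let $P_\Gamma$ be the smooth projections onto the enlarged sectors. Interpolation between $r=1,2,\infty$ gives, for $g$ of dyadic frequency,
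$$\big\|\,\|P_\Gamma g\|_r\big\|_{\ell^{\max(r,r')}_\Gamma}\lesssim\|g\|_r.$$

In case 1, apply Hölder's inequality in space, and then in $\Gamma$ with exponents $(2,4,4)$.

In case 2, first apply Bernstein's inequality to $P_\Gamma g_1$, which gives the factor $(N_1^2\theta)^{1/2}$. The exponents in $\Gamma$ are again $(2,4,4)$.

In case 3, Bernstein's inequality gives $(N_1^2\theta)^{1/4}$. The exponents in $\Gamma$ are $(4,4,4)$, so the sum over the $O(1/\theta)$ sectors costs $\theta^{-1/4}$.

Summing over $\theta\ge\underline N$ proves the three bounds. ∎
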